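\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}

\title[Low Temperature Matrix Models]{Low Temperature Matrix Models and the Complex Monge--Amp\`ere Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Langevin dynamics of the Itzykson--Zuber model, and of its frustrated versions with three or more matrices, has no metastable states at any temperature: it reaches macroscopic equilibrium in a time independent of the size of the matrices. We deduce that the equilibrium laws are exactly the matricially approximable solutions of the Dyson--Schwinger equations. Finally we prove a large deviation principle for the spectral measure of the commutator of two GOE matrices, and of other quadratic polynomials.
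\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and Earlier Work}
Two standard tools for the large $N$ limit of a matrix integral are the Langevin dynamics and the Dyson--Schwinger equations, which describe its fixed points. They are known to determine the limit at high temperature, by the work of Collins, Guionnet and Maurel-Segala \cite{CGM}, and for convex potentials, by the work of Guionnet and Shlyakhtenko \cite{GS}.

At low temperature both tools can fail. Biane and Speicher \cite{BS} showed that already for one matrix in a potential with deep wells the limiting dynamics gets trapped away from equilibrium. The Dyson--Schwinger equations then have spurious solutions. For interacting matrices it is largely unknown when this happens, see \cite{GM}. The general mixing bounds on manifolds \cite{LE,Ca} require assumptions on the critical points, and their constants depend on the dimension.

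We settle this question for the measure
\begin{equation}\label{model}
d\mu_N=\frac1{Z_N}\exp\Big(-\frac N2\Tr\,(A_1+\dots+A_r)^2\Big)\,dU_1\cdots dU_r,
\qquad A_i=U_ia^iU_i^*,
\end{equation}
where $U_i\in U(N)$ and the $a^i$ are fixed real diagonal matrices. Lowering the temperature amounts to scaling up the $a^i$.

For $r=2$ this is the Harish-Chandra--Itzykson--Zuber model. Its free energy was found by Guionnet and Zeitouni \cite{GZ}, and the convergence of its joint law is proved by Belinschi, Guionnet and Huang \cite{BGH}. For $r\ge3$ the interaction is frustrated, and \eqref{model} is a Gaussian regularization of the randomized Horn problem. Large deviation bounds for that problem were given in \cite{BGH}, and Narayanan and Sheffield \cite{NS} obtained matching bounds in the unitary case by means of hives. These works concern the Gibbs measure itself. As far as we know, the dynamics and the set of all solutions of the Dyson--Schwinger equations were understood for general spectra only at high temperature, even for $r=2$.

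\subsection{Main Results and Plan of the Paper}
In Section \ref{Sec:Dyn} we regard $A_1+\dots+A_r$ as a moment map on a product of flag varieties. We assume there that each $a^i$ has a fixed finite set of eigenvalues, with arbitrary multiplicities. The outcome is the following (see Theorem \ref{Th:relax} and Corollary \ref{Cor:relax} for the estimates).\\

\noindent{\bf Theorem 1a.} {\it At every temperature and from every initial condition, the Langevin dynamics of \eqref{model} spends a fraction $O(T^{-1}\log T+N^{-2})$ of the time interval $[0,T]$ in any macroscopic region of Gibbs measure at most $e^{-cN^2}$. The implied constant does not depend on $N$.}\\

The proof takes as a Lyapunov function the solution of a complex Monge--Amp\`ere equation, which exists by Yau's theorem \cite{Y}. Combining that theorem with the inequality of arithmetic and geometric means is a device from Demailly's proof of the Khovanskii--Teissier inequalities \cite{De}. Weights depending on a moment map appear, for torus actions, in \cite{BW}, and homogeneous bundles are used to produce such weights in \cite{PS}. The additional ingredient here is a dimension-free lower bound for plurisubharmonic functions along the diffusion.

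In Section \ref{Sec:DS} we let $N\to\infty$ and obtain the following (see Theorem \ref{Th:DS}).\\

\noindent{\bf Theorem 1b.} {\it A noncommutative law is an equilibrium law of \eqref{model} if and only if it can be approximated by matrices and solves the Dyson--Schwinger equations.}\\

Since the initial condition is arbitrary, we may start the dynamics from a sample of a model of another size or another symmetry type. This is done in Section \ref{Sec:Real} (see Theorem \ref{Th:free}).\\

\noindent{\bf Theorem 2a.} {\it The free energy of \eqref{model} converges for all limiting spectra with finite second moments. After the natural normalization, the limit is unchanged if the matrices are tied by transposition, for instance by the constraint $A_2=-A_1^T$, $A_3=-A_3^T$.}\\

Section \ref{Sec:LDP} contains an application. For the spectral measure of a polynomial in Gaussian matrices, Biane, Capitaine and Guionnet \cite{BCG} proved large deviation upper and lower bounds which are not known to match. The largest eigenvalue was treated recently in \cite{GHR}. We prove the following (see Theorem \ref{Th:LDP} for the rate function).\\

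\noindent{\bf Theorem 2b.} {\it Let $X,Y$ be independent GOE matrices. The spectral measure of $\sqrt{-1}\,[X,Y]$ satisfies a full large deviation principle at speed $N^2$. The same holds for real linear combinations of such commutators, and for real symmetric quadratic polynomials, in any number of independent GOE matrices.}

\subsection{Relation to physics literature and what remains open}
The bootstrap approach to matrix models \cite{Lin,KZ} searches for positive solutions of the loop equations, and one has to decide which of them are physical. For the model \eqref{model}, Theorem 1b says that all matricially approximable solutions are. Any of them gives the correct free energy (Corollary \ref{Cor:free}).

We do not prove that the equilibrium law is unique. We also do not treat quadratic polynomials whose values are neither symmetric nor skew-symmetric.

\section{Langevin Dynamics on Flag Varieties}\label{Sec:Dyn}

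\subsection{The Model}
In this section we fix integers $r,m\ge2$ and real numbers $a^i_1>\dots>a^i_m$, $1\le i\le r$. For each $i$ we split $\{1,\dots,N\}$ into $m$ nonempty consecutive blocks with coordinate projections $E^i_j$, and we put $a^i=\sum_ja^i_jE^i_j$. For $U\in U(N)^r$ let
$$
P^i_j=U_iE^i_jU_i^*,\qquad A_i=U_ia^iU_i^*,\qquad S=\sum_iA_i,\qquad \En=\frac N2\Tr S^2 .
$$
Thus $\mu_N$ is proportional to $e^{-\En}dU$.\\

\noindent{\bf Conventions.} Constants $C$ depend on $r$, $m$ and the numbers $a^i_j$, but never on $N$ or on the block sizes. We write $\tr=N^{-1}\Tr$. Tuples $g=(g_1,\dots,g_r)$ of matrices are multiplied componentwise, $\det g=\prod\det g_i$, $|g|^2=\sum\tr g_i^*g_i$, and $\|g\|$ is the largest operator norm of a component. The letter $G$ denotes a tuple of independent complex Ginibre matrices with entries of variance $1/N$, independent of everything else.\\

Let $\m$ be the space of tuples $\xi=z-z^*$ with each $z_i$ strictly block lower triangular. We give it the Euclidean norm
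$$
\langle\xi,\xi\rangle=\sum_i\sum_{j<l}(a^i_j-a^i_l)\Tr\,(z_{i,lj}^*z_{i,lj}),
$$
where $z_{i,lj}$ is the $(l,j)$ block of $z_i$. Elements of $\m$ act on functions by $\xi f(U)=\frac d{dt}f(Ue^{t\xi})|_{t=0}$. If $(\xi_\alpha)$ is an orthonormal basis of $\m$, the operator
$$
L=\frac1{4N}\sum_\alpha\big(\xi_\alpha^2-(\xi_\alpha\En)\,\xi_\alpha\big)
$$
is symmetric with respect to $\mu_N$. We call the diffusion generated by $L$ the \emph{Langevin dynamics}.

Let $H_i$ be the strictly block lower triangular part of $U_i^*SU_i$. Then $\xi\En=2N\langle H-H^*,\xi\rangle$, so the dynamics solves the Stratonovich equation
\begin{equation}\label{sde}
dU_t=U_t\circ dB_t+U_t\,b(U_t)\,dt,\qquad b=-\tfrac12(H-H^*).
\end{equation}
Here $B_t=z_t-z_t^*$, and the entries of $z_{i,lj}$ are independent complex Brownian motions of variance $t/(N(a^i_j-a^i_l))$. The drift $b$ is bounded by $C$ and is $C$-Lipschitz for the norm $\|\cdot\|$.

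Adding a scalar to $a^i$ changes $\En$ by a constant and does not change $L$. For the rest of this section we may therefore assume that $0<a^i_j\le\ell$ for some $\ell\le C$.

\subsection{K\"ahler Potentials}
For $g\in GL_N(\mathbb C)^r$ let $g_{i,\le j}$ consist of the first $j$ blocks of columns of $g_i$. The spans of these columns define a point of a product $X$ of $r$ partial flag varieties. We regard functions on $X$ as functions of $g$. With $a^i_{m+1}=0$, put
$$
u_0(g)=\sum_{i,j}(a^i_j-a^i_{j+1})\log\det\,(g_{i,\le j}^*\,g_{i,\le j}).
$$
This function vanishes on unitary tuples. For invertible block upper triangular $p$ we have
\begin{equation}\label{equiv}
u_0(gp)=u_0(g)+\sum_{i,j}a^i_j\log|\det p_{i,jj}|^2,\qquad
u_0(g)\le\ell\log\det(1+g^*g).
\end{equation}
The inequality holds because every principal minor of $g_i^*g_i$ is at most $\det(1+g_i^*g_i)$.

In the holomorphic chart $z\mapsto U(1+z)$ we have $u_0=\langle z-z^*,z-z^*\rangle+O(z^3)$. Hence $\omega=\ddb u_0$ is a K\"ahler form on $X$. Its normalized volume form is the image of $dU$.

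\begin{definition}
A function on $X$ is \emph{invariant} if it is fixed by the diagonal action of $U(N)$. A smooth real invariant function $\varphi$ is \emph{admissible} if $\omega+\ddb\varphi>0$ and $\max\varphi=0$.
\end{definition}

Let $\varphi$ be admissible and put $u=u_0+\varphi$. This is a plurisubharmonic function which also satisfies \eqref{equiv}. In particular it is locally bounded above, so it extends to a plurisubharmonic function on all tuples of matrices. Let $\Omega$ be the matrix of $\omega+\ddb\varphi$ in an $\omega$-orthonormal frame. Define a Hermitian matrix $\Phi$, depending on the point of $X$, by
$$
\Tr(\Phi Y)=\frac12\frac d{dt}\,u(e^{tY}g_1,\dots,e^{tY}g_r)\Big|_{t=0},\qquad Y=Y^*.
$$
For $\varphi=0$ one gets $\Phi=S$.

\begin{lemma}\label{Lem:moment}
We have $\Tr\Phi=\Tr S$, $\|\Phi\|\le r\ell$, and
\begin{equation}\label{Lphi}
NL\varphi=\Tr(\Omega-1)-N\Tr S(\Phi-S).
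\end{equation}
\end{lemma}

\begin{proof}
Scalar matrices act trivially on $X$, which gives the first claim.

The function $u(e^{tY}g)$ is subharmonic in $t\in\mathbb C$ and depends only on $\operatorname{Re}t$, so it is convex on $\mathbb R$. It differs by a bounded function from $u_0(e^{tY}g)$, whose derivative is at most $2r\ell\Tr|Y|$ in absolute value. By convexity its own derivative obeys the same bound. This gives the second claim.

If $z$ has a single nonzero entry, then $Ue^{z-z^*}$ and $U(1+z)$ define the same point of $X$ up to $O(z^3)$. Therefore $\frac14\sum\xi_\alpha^2\varphi=\Tr(\Omega-1)$. On $X$ the vector $H-H^*$ is the velocity of the curve $t\mapsto e^{tS}U$. So the derivative of $\varphi$ along $b$ is $-\Tr S(\Phi-S)$, and \eqref{Lphi} follows.
\end{proof}

\subsection{The Monge--Amp\`ere Equation}
We use the Calabi--Yau theorem \cite{Y} in the following form. On a compact connected K\"ahler manifold $(\hat X,\hat\omega)$ of dimension $n$, every smooth positive volume form of total mass $\int\hat\omega^n$ equals $(\hat\omega+\ddb\hat\varphi)^n$ for a smooth $\hat\varphi$ with $\hat\omega+\ddb\hat\varphi>0$. The function $\hat\varphi$ is unique up to a constant.

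For a real function $\psi$ on $X$ we write
$$
\mathcal P_N(\psi)=\frac1{N^2}\log\int e^{N^2\psi}\,d\mu_N .
$$

\begin{proposition}\label{Prop:MA}
For every smooth real invariant $\psi$ and every $\eta>0$ there is an admissible $\varphi$ such that, everywhere on $X$,
$$
\psi\le\mathcal P_N(\psi)+\frac1NL\varphi+\eta .
$$
\end{proposition}

\begin{proof}
Let $\kappa$ be a large integer and $h=N\kappa^2$. Let $\hat X$ be the manifold of tuples consisting of an $N$-dimensional subspace of $\mathbb C^{N+h}$ and $r$ flags of the given types inside it. This is the homogeneous bundle
$$
\hat X=U(N+h)\times_{U(N)\times U(h)}X
$$
over the Grassmannian. Its points are given by tuples of $(N+h)\times N$ matrices $\hat g_i$ with a common image. The potential $u_0(\hat g)+\frac\kappa r\log\det(\hat g^*\hat g)$ defines a K\"ahler form on a product of flag varieties of $\mathbb C^{N+h}$. Let $\hat\omega$ be its restriction to $\hat X$.

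The function $\psi$ extends to a $U(N+h)$-invariant function $\hat\psi$ on $\hat X$. We solve
\begin{equation}\label{CY}
(\hat\omega+\ddb\hat\varphi)^n=c\,e^{N^2\hat\psi}\,\hat\omega^n,\qquad\max\hat\varphi=0,
\end{equation}
where $c$ is fixed by the total mass. By uniqueness $\hat\varphi$ is $U(N+h)$-invariant. Its restriction $\varphi$ to the fiber $X$ is thus admissible.

Near this fiber we use the coordinates $\hat g_i=\binom1Zg_i$, where $Z$ is an $h\times N$ matrix. The matrix $\binom1Z$ is an isometry times $(1+Z^*Z)^{1/2}$. So, up to a pluriharmonic term, the potential of $\hat\omega+\ddb\hat\varphi$ is
\begin{multline*}
u\big((1+Z^*Z)^{1/2}g\big)+\kappa\log\det(1+Z^*Z)\\
=u(g)+\Tr\big((\kappa+\Phi)Z^*Z\big)+O(Z^4).
\end{multline*}
At $Z=0$ its complex Hessian is the direct sum of that of $u$ and of $h$ copies of $\kappa+\Phi$. The same computation applies to $\hat\omega$, with $S$ in place of $\Phi$. Hence on $X$ equation \eqref{CY} reads
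$$
\det\Omega\cdot\det(1+\Phi/\kappa)^h=c\,e^{N^2\psi}\det(1+S/\kappa)^h .
$$
Integration over the fibers shows that $c^{-1}$ is the mean of $e^{N^2\psi}$ for the probability measure proportional to $\det(1+S/\kappa)^h\,dU$.

Now let $\kappa\to\infty$ with $N$ fixed. By Lemma \ref{Lem:moment}, uniformly in $\varphi$,
$$
h\log\det(1+\Phi/\kappa)=N\kappa\Tr S-\frac N2\Tr\Phi^2+O(N^2/\kappa),
$$
and the same holds with $S$ in place of $\Phi$. Since $\Tr S$ is constant, we obtain
$$
N^2\big(\psi-\mathcal P_N(\psi)\big)=\log\det\Omega-\frac N2(\Tr\Phi^2-\Tr S^2)+O(N^2/\kappa).
$$
We have $\log\det\Omega\le\Tr(\Omega-1)$ and $\Tr\Phi^2-\Tr S^2\ge2\Tr S(\Phi-S)$. By \eqref{Lphi} the right hand side is therefore at most $NL\varphi+O(N^2/\kappa)$.
\end{proof}

\subsection{Dimension-Free Estimates}
We have no control over the derivatives or the minimum of the function $\varphi$ just constructed. The next two statements use only its admissibility. For $\delta>0$ let
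$$
u_\delta(g)=\E\,u(g+\delta G).
$$
We shall repeatedly use the mean value inequality: if $v$ is plurisubharmonic and the law of $Z$ is invariant under $Z\mapsto e^{\sqrt{-1}\,t}Z$, then $\E\,v(x+sZ)$ is nondecreasing in $s\ge0$.

\begin{lemma}\label{Lem:Harnack}
For all admissible $\varphi$, all tuples $g,g'$ and all $\delta>0$,
$$
u_\delta(g)\ge u(g')-CN\Big(1+\log\big(1+\delta^{-2}|g-g'|^2\big)\Big).
$$
\end{lemma}

\begin{proof}
Put $v(Y)=u(g+\delta Y)$. By \eqref{equiv}, $v(Y)-\ell\log\det(1+Y^*Y)$ is bounded above. Hence the function
$$
\tilde v(P,Q)=v(PQ^{-1})+\ell\log|\det Q|^2
$$
is at most $\ell\log\det(P^*P+Q^*Q)$ plus a constant. It therefore extends to a plurisubharmonic function of all pairs of tuples. For invertible $k$ it satisfies $\tilde v(Pk,Qk)=\tilde v(P,Q)+\ell\log|\det k|^2$. Let $G_1,G_2$ be independent copies of $G$. We estimate $\E\,\tilde v(G_1,G_2)$ from both sides.

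Given $Y$, complete $V_1=\binom Y1(1+Y^*Y)^{-1/2}$ to a tuple $(V_1,V_2)$ of unitary $2N\times2N$ matrices. Then $\binom{G_1}{G_2}$ has the same law as $V_1G_1+V_2G_2$. The mean value inequality in $G_2$ gives
\begin{align*}
\E\,\tilde v(G_1,G_2)&\ge\E\,\tilde v(V_1G_1)\\
&=v(Y)-\ell\log\det(1+Y^*Y)+\ell\,\E\log|\det G_1|^2 .
\end{align*}

Next, $w(Q)=\E\,\tilde v(G_1,Q)$ is plurisubharmonic, and $w(Qk)=w(Q)$ for unitary $k$. Suppose $\|Q\|\le s$ with $s\ge1$. Write the singular value decomposition of $Q$ and apply the maximum principle to each singular value, regarded as a complex variable in the disc of radius $s$. This yields
$$
w(Q)\le w(s\cdot1)=\E\,v(G_1/s)+2r\ell N\log s\le\E\,v(G_1)+2r\ell N\log s .
$$
Consequently $\E\,\tilde v(G_1,G_2)\le u_\delta(g)+2r\ell N\,\E\log_+\|G_2\|$.

It remains to take $Y=(g'-g)/\delta$. We have $\log\det(1+Y^*Y)\le rN\log(1+|Y|^2)$ by concavity, and the bounds $\E\log|\det G|^2\ge-CN$ and $\E\|G\|\le C$ are standard.
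\end{proof}

Let $\delta_k=2^{-2^k}$, so that $\delta_{k+1}=\delta_k^2$. Put $t_0=0$ and $t_{k+1}=t_k+\ell\delta_k^2$. Note that $t_k\le\ell$.

\begin{proposition}\label{Prop:loglog}
For every admissible $\varphi$ and every initial condition of \eqref{sde},
$$
\E\,u_{\delta_k}(U_{t_k})\ge-C(k+1)N .
$$
\end{proposition}

\begin{proof}
For $k=0$ apply Lemma \ref{Lem:Harnack} with a unitary $g'$ at which $\varphi=0$.

For the inductive step write $\delta=\delta_k$, $U=U_{t_k}$, $U'=U_{t_{k+1}}$ and $z=z_{t_{k+1}}-z_{t_k}$. The entries of $z$ below the diagonal blocks have variances between $\delta^2/N$ and $C\delta^2/N$. Let $p$ be an independent block upper triangular tuple, diagonal blocks included, with independent complex Gaussian entries of variance $\delta^2/N$. Then $z+p$ has the law of $\delta G+z'$, where $z'$ is an independent centered complex Gaussian tuple. The mean value inequality and the unitary invariance of $G$ give
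$$
\E\,u\big(U(1+z+p)\big)\ge\E\,u_\delta(U).
$$
Put $g'=U(1+z+p)e^{-p-z^*}$. The last factor is block upper triangular. By \eqref{equiv} it changes $u$ by $-2\operatorname{Re}\sum a^i_j\Tr p_{i,jj}$, which has mean zero. Thus $\E\,u(g')\ge\E\,u_\delta(U)$.

The variables $\|z\|/\delta$ and $\|p\|/\delta$ have Gaussian tails uniformly in $N$. Expanding the exponential, we find $\E|g'-U(1+z-z^*)|^2\le C\delta^4$. The It\^o form of \eqref{sde} has bounded drift, so the It\^o isometry gives $\E|U'-U(1+z-z^*)|^2\le C\delta^4$ as well. Hence $\E|U'-g'|^2\le C\delta_{k+1}^2$. By Lemma \ref{Lem:Harnack} at scale $\delta_{k+1}$,
$$
\E\,u_{\delta_{k+1}}(U')\ge\E\,u(g')-CN\ge\E\,u_{\delta_k}(U)-CN ,
$$
which completes the induction.
\end{proof}

\noindent{\bf Remark.} A single application of Lemma \ref{Lem:Harnack} would cost $N\log(1/\delta_k)$, whereas the proposition costs $N\log\log(1/\delta_k)$. We need this gain because $\delta_k$ will be exponentially small in the running time.

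\subsection{Relaxation to Equilibrium}
The central estimate of the paper follows by combining the two propositions.

\begin{theorem}\label{Th:relax}
Let $\psi$ be a smooth real invariant function on $X$ with $|\psi(U)-\psi(V)|\le K\|U-V\|$ for all unitary tuples $U,V$. For every $N$, every initial condition and every $T\ge2$,
\begin{equation}\label{main}
\frac1T\int_0^T\E\,\psi(U_t)\,dt\le\mathcal P_N(\psi)+C\,\frac{K+\log T}T .
\end{equation}
\end{theorem}

\begin{proof}
Take $\varphi$ from Proposition \ref{Prop:MA}. Fix $k$ and put $g=U_{t_k}+\delta_kG$. Proposition \ref{Prop:loglog} and \eqref{equiv} give
$$
\E\,\varphi(g)=\E\,u(g)-\E\,u_0(g)\ge-C(k+1)N .
$$

Let $V$ be the unitary tuple obtained from $g$ by block Gram--Schmidt: each block of columns is projected off the preceding ones and replaced by its polar factor. It defines the same point of $X$ as $g$. There are only $m$ steps, and each is Lipschitz in operator norm near the unitary group. Therefore $\|V-U_{t_k}\|\le C\delta_k\|G\|$, the bound being trivial when $\delta_k\|G\|$ is not small.

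Let $V_t$, $t\ge t_k$, solve \eqref{sde} with the same $B$ and with $V_{t_k}=V$. Then
$$
d(V_tU_t^{-1})=V_t\big(b(V_t)-b(U_t)\big)U_t^{-1}\,dt .
$$
By Gronwall's lemma, $\E\|V_t-U_t\|\le C\delta_ke^{CT}$ for $t_k\le t\le t_k+T$. Since $\varphi\le0$, It\^o's formula gives
$$
\int_{t_k}^{t_k+T}\E\,L\varphi(V_t)\,dt\le-\E\,\varphi(V)\le C(k+1)N .
$$
We integrate the inequality of Proposition \ref{Prop:MA} along $V_t$, replace $V_t$ by $U_t$, and let $\eta\to0$:
$$
\frac1T\int_{t_k}^{t_k+T}\E\,\psi(U_t)\,dt\le\mathcal P_N(\psi)+\frac{C(k+1)}T+CK\delta_ke^{CT}.
$$
Choose the least $k$ with $\delta_ke^{CT}\le1/T$. Then $k+1\le C\log T$. Finally, $t_k\le\ell$ and the oscillation of $\psi$ is at most $2K$, so moving the time interval to $[0,T]$ costs at most $2K\ell/T$.
\end{proof}

\begin{corollary}\label{Cor:relax}
Let $\chi:X\to[0,1]$ be smooth, invariant and $K$-Lipschitz, and suppose that $\mu_N(\chi>0)\le e^{-cN^2}$ with $c>0$. Then
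$$
\frac1T\int_0^T\E\,\chi(U_t)\,dt\le\frac{\log2}{cN^2}+C\,\frac{K+c^{-1}\log T}T .
$$
\end{corollary}

\begin{proof}
Apply \eqref{main} to $\psi=c\chi$, for which $\int e^{N^2\psi}d\mu_N\le2$.
\end{proof}

\section{The Dyson--Schwinger Equations}\label{Sec:DS}
In this section we describe what Theorem \ref{Th:relax} says at $N=\infty$.

\subsection{Noncommutative Laws}
Consider the universal unital $*$-algebra generated by selfadjoint elements $p^i_j$ with $p^i_jp^i_l=\delta_{jl}p^i_j$ and $\sum_jp^i_j=1$. A \emph{law} is a tracial state on this algebra. Laws carry the topology of pointwise convergence, and $|\tau(w)|\le1$ for every word $w$ in the generators. We write $|w|$ for the length of $w$, and we keep the notation $A_i=\sum_ja^i_jp^i_j$ and $S=\sum A_i$.

A unitary tuple $U$ has the law $\tau_U(w)=\tr w(P)$. We call a law \emph{approximable} if it is a limit of laws of matrix projections, of any sizes.

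For a word $q$ put
$$
\Lambda_i(q;\tau)=\sum_{q=q'p^i_jq''}\big(\tau(q')\tau(p^i_jq'')-\tau(q'p^i_j)\tau(q'')\big)-\tau\big(q\,[A_i,S]\big).
$$
The sum runs over all letters of $q$ with upper index $i$. We extend $\Lambda_i$ linearly in $q$. The \emph{Dyson--Schwinger equations} are
\begin{equation}\label{DS}
\Lambda_i(q;\tau)=0\qquad\text{for all $i$ and $q$},
\end{equation}
compare \cite{V,CGM}.

They arise as follows. For skew-adjoint $q$ consider the vector field $\dot U_i=q(P)U_i$, the other components being fixed. The linear map $\xi\mapsto Y\xi Y'$ has trace $\Tr Y\Tr Y'$, and the derivative of $\En$ along the field is $N\Tr(q[A_i,S])$. So the divergence of the field with respect to $\mu_N$ is
\begin{equation}\label{div}
N^2\Lambda_i(q;\tau_U).
\end{equation}

\subsection{The Limiting Dynamics}
For any matrix $Y$, the covariation of the noise in \eqref{sde} is
\begin{equation}\label{cov}
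dB_i\,Y\,dB_{i'}=-\delta_{ii'}\sum_{j\ne l}\frac{\tr(E^i_lY)}{|a^i_j-a^i_l|}\,E^i_j\,dt .
\end{equation}
Moreover $U_ib_iU_i^*=-\frac12\sum_{j<l}(P^i_lSP^i_j-P^i_jSP^i_l)$. For a word $w$ of length $n$, It\^o's formula therefore gives
\begin{equation}\label{Ito}
d\tau_{U_t}(w)=\mathcal D_w(\tau_{U_t})\,dt+d(\text{martingale}),
\end{equation}
where the martingale has variance at most $Cn^2t/N^2$. The expression $\mathcal D_w(\tau)$ depends neither on $N$ nor on the block sizes. It is a linear combination, with coefficients bounded by $C$, of
\begin{itemize}
\item at most $Cn$ terms $\tau(w')$ with $|w'|\le n+3$;
\item for each $0\le k\le n$, at most $Cn$ terms $\tau(w')\tau(w'')$ with $|w'|=k+1$ and $|w''|=n-k+1$.
\end{itemize}

\begin{definition}
A sequence of random continuous paths of laws $\tau^N_t$ is an \emph{asymptotic solution} if for all $w$ and $t$
$$
\lim_{N\to\infty}\E\Big|\tau^N_t(w)-\tau^N_0(w)-\int_0^t\mathcal D_w(\tau^N_s)\,ds\Big|=0 .
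$$
\end{definition}

\begin{lemma}\label{Lem:unique}
Let $\tau^N_t$ and $\tilde\tau^N_t$ be asymptotic solutions defined on common probability spaces. If $\E|\tau^N_t(w)-\tilde\tau^N_t(w)|\to0$ for all $w$ at $t=0$, then the same holds at every $t\ge0$.
\end{lemma}

\begin{proof}
We use Ovsyannikov's argument with a scale of norms. Put
$$
e_n(t)=\limsup_{N\to\infty}\max_{|w|\le n}\E|\tau^N_t(w)-\tilde\tau^N_t(w)|\le2 .
$$
By the form of $\mathcal D_w$ and Fatou's lemma, $e_n(t)\le Cn\int_0^t\sum_{k\le n+3}e_k(s)\,ds$. Let $R(x,t)=\sup_nx^ne_n(t)$. For $\frac14\le x<y\le\frac12$ we have $\sum_{k\le n+3}e_k(s)\le Cy^{-n}R(y,s)$ and $n(x/y)^n\le(y-x)^{-1}$. Hence
$$
R(x,t)\le\frac C{y-x}\int_0^tR(y,s)\,ds .
$$
Iterating $k$ times with equal steps from $\frac14$ to $\frac12$ gives
$$
R(\tfrac14,t)\le2\,(4Ckt)^k/k!\le2\,(4eCt)^k .
$$
So all $e_n(t)$ vanish for $t\le(8eC)^{-1}$. We then repeat the argument on consecutive time intervals of this length.
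\end{proof}

\begin{lemma}\label{Lem:stationary}
If $\tau$ is approximable and satisfies \eqref{DS}, then $\mathcal D_w(\tau)=0$ for all $w$.
\end{lemma}

\begin{proof}
Let $f(U)$ be the real or the imaginary part of $\tau_U(w)$. The vector field $N\sum(\xi_\alpha f)\xi_\alpha$ has the form $\dot U_i=q_i(P)U_i$, with skew-adjoint polynomials $q_i$ which do not depend on $N$ or on the block sizes. Its divergence with respect to $\mu_N$ is $4N^2Lf$. By \eqref{div}, $Lf=\frac14\sum_i\Lambda_i(q_i;\tau_U)$. Thus $\mathcal D_w$ agrees on matrix laws with a fixed linear combination of the expressions $\Lambda_i$. By continuity it does so on approximable laws.
\end{proof}

\subsection{Equilibrium Laws}
Assume now that $\tr E^i_j$ converges as $N\to\infty$ to a positive limit $\vartheta^i_j$. We only consider laws with $\tau(p^i_j)=\vartheta^i_j$. The following theorem identifies the laws whose Gibbs probability is not exponentially small. We call them \emph{equilibrium laws}.

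\begin{theorem}\label{Th:DS}
The following are equivalent.
\begin{enumerate}
\item $\tau$ is approximable and satisfies the Dyson--Schwinger equations \eqref{DS}.
\item $\lim_NN^{-2}\log\mu_N(\tau_U\in\mathcal O)=0$ for every neighborhood $\mathcal O$ of $\tau$.
\item $\limsup_NN^{-2}\log\mu_N(\tau_U\in\mathcal O)=0$ for every neighborhood $\mathcal O$ of $\tau$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). Taking direct sums of copies of approximating matrices, and correcting ranks by $o(N)$, we find for every $N$ an initial condition $U_0$ with $\tau_{U_0}\to\tau$. By Lemma \ref{Lem:stationary} the constant path $\tau$ is an asymptotic solution. By \eqref{Ito} and Lemma \ref{Lem:unique}, $\tau_{U_t}\to\tau$ in probability for each $t$.

Let $\psi$ be a smooth real function of finitely many moments of a law. As a function of $U$ it is invariant and Lipschitz uniformly in $N$. Letting $N\to\infty$ and then $T\to\infty$ in \eqref{main}, we get
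\begin{equation}\label{tangent}
\psi(\tau)\le\liminf_{N\to\infty}\mathcal P_N(\psi).
\end{equation}
Choose $\psi\le0$ with $\psi(\tau)=0$ and $\psi\le-1$ outside $\mathcal O$. Then $\mu_N(\tau_U\in\mathcal O)+e^{-N^2}\ge e^{-o(N^2)}$, which proves (2). Clearly (2) implies (3).

Assume (3). Then $\tau$ is approximable. If \eqref{DS} fails, there are $i$ and a skew-adjoint $q$ with $\Lambda_i(q;\tau)=2c>0$. Under the flow $\dot U_i=q(P)U_i$ each moment changes at a speed bounded uniformly in $N$. So there are $\mathcal O$ and $t>0$ such that $\Lambda_i(q;\tau_U)\ge c$ up to time $t$ along every trajectory starting in $\mathcal O$. By \eqref{div} the flow multiplies the measure of $\{\tau_U\in\mathcal O\}$ by at least $e^{ctN^2}$. Hence this measure is at most $e^{-ctN^2}$, contrary to (3).
\end{proof}

\section{Free Energy and Real Forms}\label{Sec:Real}
In this section we compare models of different sizes and symmetry types. The $a^i$ are now arbitrary real diagonal matrices with nonincreasing entries.

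\subsection{Real Forms}
Fix a sign $\varepsilon$ and an involution $\sigma$ of $\{1,\dots,r\}$. Let $\Pi$ be the identity matrix if $\varepsilon=1$, and the matrix of the order reversing permutation if $\varepsilon=-1$. Call $a=(a^i)$ \emph{compatible} if $a^{\sigma(i)}=\varepsilon\Pi a^i\Pi$ for all $i$. Define
$$
\Theta(U)_i=\overline{U}_{\sigma(i)}\Pi,\qquad\theta(g)_i=\Pi\,\overline g_{\sigma(i)}\Pi .
$$
For compatible $a$ we have $S(\Theta U)=\varepsilon S(U)^T$, so $\Theta$ preserves $\En$. Since $\Theta(Ug)=\Theta(U)\theta(g)$, the fixed set $\M$ of $\Theta$ is a coset of the fixed subgroup of $\theta$. Let $d_\M U$ be its invariant probability measure. Under $d_\M U$ the orbits of $\sigma$ are independent, and
\begin{itemize}
\item if $\sigma(i)=i$, then $A_i$ is uniform on the $O(N)$-orbit of Hermitian matrices with $A_i^T=\varepsilon A_i$ and with the spectrum of $a^i$;
\item if $\sigma(i)\ne i$, then $A_i$ is uniform on its unitary orbit and $A_{\sigma(i)}=\varepsilon A_i^T$.
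\end{itemize}

\begin{lemma}\label{Lem:real}
Let $a$ be compatible and have fixed eigenvalues $a^i_j$, as in Section \ref{Sec:Dyn}. There is a stationary diffusion $U_t$ on $\M$, with law proportional to $e^{-\En/2}d_\M U$, such that $\tau_{U_t}$ is an asymptotic solution.
\end{lemma}

\begin{proof}
The map $\theta$ is an isometric involution of $\m$. Let $(\xi_\alpha)$ now be an orthonormal basis of its fixed space $\m^\theta$. The operator $\frac1{2N}\sum(\xi_\alpha^2-\frac12(\xi_\alpha\En)\xi_\alpha)$ on $\M$ is symmetric for $e^{-\En/2}d_\M U$. We take the corresponding stationary diffusion.

At points of $\M$ the gradient of $\En$ lies in $\m^\theta$, because $\En$ is $\Theta$-invariant. So this diffusion solves \eqref{sde} with the same drift $b$ and with $B$ replaced by $(B+\theta B)/\sqrt2$. The process $\theta B$ has the same law as $B$. Hence the covariation \eqref{cov} is changed only by cross terms. Up to factors $\Pi$ these have the form
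$$
dB_i\,Y\,d\overline B_i=d\overline B_i\,Y\,dB_i=\frac1N\sum_{j\ne l}\frac{E^i_jY^TE^i_l}{|a^i_j-a^i_l|}\,dt ,
$$
and their norm is at most $C\|Y\|N^{-1}dt$. Thus \eqref{Ito} holds with an additional drift $O(n^2/N)$.
\end{proof}

\subsection{Convergence of the Free Energy}
Put
$$
f_N(a)=\frac1{N^2}\log\int e^{-\En}\,dU,\qquad
f^\M_N(a)=\frac2{N^2}\log\int e^{-\En/2}\,d_\M U,
$$
where $a$ is compatible in the second case. Both functions satisfy
\begin{equation}\label{Lip}
|f(a)-f(a')|\le r\,(|a|+|a'|)\,|a-a'| .
\end{equation}
Let $W_1$ and $W_2$ denote the Wasserstein distances. Since the entries are ordered, $|a-a'|^2$ is the sum of the squared $W_2$-distances between the spectral measures.

\begin{theorem}\label{Th:free}
There is a function $F$ of $r$ probability measures with finite second moments, with the following property. If the spectral measures of $a_N=(a^i_N)$ converge in $W_2$ to $\rho=(\rho_i)$, then $f_N(a_N)\to F(\rho)$. If in addition the $a_N$ are compatible, then $f^\M_N(a_N)\to F(\rho)$. The same holds along any subsequence of sizes.
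\end{theorem}

\begin{proof}
Let $f^\bullet_N$ be either $f_N$ or $f^\M_N$. We claim that for every sequence of positive integers $k=k_N$,
\begin{equation}\label{compare}
f^\bullet_N(a_N)-f_{kN}(a_N\otimes1_k)\longrightarrow0 .
\end{equation}
By \eqref{Lip} it suffices to prove this when the $a^i_N$ have $m$ fixed distinct eigenvalues. Indeed, take $m$ odd and large. Let $a^i_j$ be the average of the nonincreasing quantile function of $\rho_i$ over $[\frac{j-1}m,\frac jm]$, plus $m^{-2}(\frac{m+1}2-j)$. Choose block sizes $N/m+O(m)$, the same for all $i$ and symmetric under $j\mapsto m+1-j$. This approximates $a_N$ and preserves compatibility.

For $s\in[0,1]$ put
$$
g_N(s)=f^\bullet_N(\sqrt s\,a_N),\qquad\hat g_N(s)=f_{kN}(\sqrt s\,a_N\otimes1_k).
$$
These functions are convex, vanish at $0$, and have derivatives bounded by $C$.

Fix $s>0$, and run all processes with the eigenvalues $\sqrt s\,a^i_j$. Let $U_t$ be the stationary process of size $N$, given by \eqref{sde} or by Lemma \ref{Lem:real}. Let $\hat U_t$ be the solution of \eqref{sde} of size $kN$ started at $U_0\otimes1_k$. Both give asymptotic solutions, and $\tau_{\hat U_0}=\tau_{U_0}$.

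Take $s'\in[0,1]$ and $\psi=-\frac12(s'-s)\tr S^2$, where $S$ is formed with the unscaled eigenvalues. Then $\E\,\psi(U_t)=(s'-s)g_N'(s)$ for all $t$. By Lemma \ref{Lem:unique} the same holds for $\hat U_t$ up to $o(1)$. On the other hand $\mathcal P_{kN}(\psi)=\hat g_N(s')-\hat g_N(s)$. Apply Theorem \ref{Th:relax} to $\hat U_t$, let $N\to\infty$, and then let $T\to\infty$. We obtain
$$
\hat g_N(s')-\hat g_N(s)\ge(s'-s)\,g_N'(s)-o(1).
$$
Let $s_j=j/n$. For $1\le j<n$, the increments of $\hat g_N$ and of $g_N$ over $[s_j,s_{j+1}]$ thus both lie between $g_N'(s_j)/n$ and $g_N'(s_{j+1})/n$, up to $o(1)$. The increments over $[0,s_1]$ are $O(1/n)$. Summing, we get $|g_N(1)-\hat g_N(1)|\le C/n+o(1)$. Since $n$ is arbitrary, \eqref{compare} follows.

As $k_N$ was arbitrary, \eqref{compare} is uniform in $k$. For two sizes $N,N'\to\infty$, the numbers $f_{NN'}(a_N\otimes1_{N'})$ and $f_{NN'}(a_{N'}\otimes1_N)$ differ by $o(1)$, by \eqref{Lip}. Hence $f_N(a_N)$ is a Cauchy sequence, and $f^\M_N(a_N)$ has the same limit. By \eqref{Lip} this limit depends only on $\rho$.
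\end{proof}

Return for a moment to the setting of Theorem \ref{Th:DS}, so that $\rho_i=\sum_j\vartheta^i_j\delta_{a^i_j}$.

\begin{corollary}\label{Cor:free}
For each $s\in(0,1]$ let $\tau_s$ be any approximable solution of \eqref{DS} for the eigenvalues $\sqrt s\,a^i_j$. Then, with $S=\sum a^i_jp^i_j$,
$$
F(\rho)=-\frac12\int_0^1\tau_s(S^2)\,ds .
$$
\end{corollary}

\begin{proof}
Apply \eqref{tangent} to $\psi(\tau)=-\frac12(s'-s)\tau(S^2)$. It shows that $-\frac12\tau_s(S^2)$ is a subgradient at $s$ of the convex function $\lim g_N$.
\end{proof}

\noindent{\bf Remark.} Theorems \ref{Th:DS} and \ref{Th:free} also compute the Haar measure of small neighborhoods of any approximable solution $\tau$ of \eqref{DS}. Its orbital microstates free entropy \cite{HMU} equals $F(\rho)+\frac12\tau(S^2)$, whether one uses $\limsup$ or $\liminf$ in the definition.

\section{Quadratic Polynomials in GOE Matrices}\label{Sec:LDP}
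In this last section $X_1,\dots,X_d$ are independent real symmetric matrices with densities proportional to $e^{-\frac N4\Tr X^2}$. We consider a Hermitian matrix of one of the two forms
\begin{align*}
Q&=\sum c_{kl}X_kX_l+\sum c_kX_k+c_0, & c_{kl}&=c_{lk} & &(\varepsilon=1),\\
Q&=\sqrt{-1}\,\sum c_{kl}X_kX_l, & c_{kl}&=-c_{lk} & &(\varepsilon=-1),
\end{align*}
with real coefficients. All large deviation principles (LDP) have speed $N^2$. The space of probability measures carries the weak topology unless we say otherwise.

\subsection{Reduction to Real Forms}
The joint law of the $X_k$ is invariant under orthogonal transformations of the index $k$. If $\varepsilon=1$ we may therefore assume that $(c_{kl})$ is diagonal. Then $Q$ is a sum of independent orthogonally invariant matrices, each a polynomial in one $X_k$.

If $\varepsilon=-1$ we may assume that $Q$ is a real linear combination of matrices $\sqrt{-1}\,[X,Y]$ formed from disjoint pairs of the $X_k$. Put $Z=X+\sqrt{-1}\,Y$ and $W=ZZ^*$. Then
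$$
\sqrt{-1}\,[X,Y]=\tfrac12(W^T-W).
$$
The law of $Z$ is invariant under $Z\mapsto UZU^T$ for unitary $U$, so $W$ is unitarily invariant.

In both cases $Q=A_1+\dots+A_{r-1}$. Given their spectra, the $A_i$ are distributed as under $d_\M U$, for a suitable involution $\sigma$. We extend $\sigma$ by $\sigma(r)=r$. Let $\rho^N$ be the tuple of spectral measures of $A_1,\dots,A_{r-1}$. Let $\Gamma$ be an independent Hermitian matrix with $\Gamma^T=\varepsilon\Gamma$ and density proportional to $e^{-\frac N4\Tr\Gamma^2}$.

We use the following known fact. The empirical measures of the eigenvalues of $X$, of the eigenvalues of $\Gamma$, and of the singular values of $Z$ satisfy LDPs with good rate functions. For the GOE this is due to Ben Arous and Guionnet \cite{BG}, and for the other Gaussian symmetry classes see \cite{ES}. By the contraction principle, $\rho^N$ satisfies an LDP with a good rate function $J$. Likewise, for $R>0$, the spectral measure of $\Gamma/R$ satisfies an LDP with a good rate function $J_R$.

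\subsection{The Large Deviation Principle}
Let $\chi_R(x)=\max(-R,\min(x,R))$, and let $m_2(\nu)$ be the second moment of $\nu$. For $m_2(\nu)<\infty$ put
$$
\Psi_R(\rho,\nu)=F\big((R\chi_R)_*\rho_1,\dots,(R\chi_R)_*\rho_{r-1},(-R)_*\nu\big)+\tfrac12R^2m_2(\nu),
$$
where $(-R)_*$ is the pushforward under $x\mapsto-Rx$. Define
$$
I_R(\nu)=\inf_\rho\Big(J(\rho)+J_R(\nu)-\tfrac12\Psi_R(\rho,\nu)\Big),
$$
and set $I_R(\nu)=\infty$ if $m_2(\nu)=\infty$. Let $d_L$ be the L\'evy distance.

\begin{theorem}\label{Th:LDP}
The spectral measure of $Q$ satisfies an LDP at speed $N^2$ with the good rate function
$$
I(\nu)=\sup_{\delta>0}\ \liminf_{R\to\infty}\ \inf_{d_L(\nu',\nu)<\delta}I_R(\nu'),
$$
where $R$ runs over the positive integers.
\end{theorem}

\begin{proof}
We first treat $Q_R=D+\Gamma/R$, where $D=\sum_{i<r}\chi_R(A_i)$. Since $\chi_R$ is odd, the truncation preserves compatibility. The law of $(\rho^N,Q_R)$ has a density with respect to the law of $(\rho^N,\Gamma/R)$. At a point $(\rho,Y)$ this density is
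\begin{equation}\label{density}
\E\Big[\exp\Big(\frac{N^2R^2}4\big(2\tr DY-\tr D^2\big)\Big)\ \Big|\ \rho^N=\rho\Big].
\end{equation}
By orthogonal invariance it depends on $Y$ only through its spectral measure $\nu$. We write it as $\exp(\frac12N^2\Psi_{R,N}(\rho,\nu))$. Averaging over the orbit of $Y$ shows that $\Psi_{R,N}$ is given by the formula for $\Psi_R$, with $f^\M_N$ in place of $F$.

Since $\|D\|\le rR$, formula \eqref{density} shows that $\Psi_{R,N}$ is Lipschitz in $\nu$ for $W_1$, and bounded at $\nu=\delta_0$, uniformly in $N$ and $\rho$. Suppose that $\rho^N\to\rho$ weakly and $\nu^N\to\nu$ in $W_1$, with $m_2(\nu)<\infty$. At a cost $o(1)$ we may replace $\nu^N$ by spectral measures of the same symmetry which converge to $\nu$ in $W_2$. Theorem \ref{Th:free} then gives
\begin{equation}\label{cont}
\Psi_{R,N}(\rho^N,\nu^N)\longrightarrow\Psi_R(\rho,\nu).
\end{equation}

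For large $t$ we have $\mathbb P(\tr\Gamma^2>t)\le e^{-ctN^2}$, and similarly for the $X_k$. Hence $J_R(\nu)=\infty$ when $m_2(\nu)=\infty$. It also follows that both laws of the pair $(\rho,\nu)$ are exponentially tight for the product of the weak and the $W_1$ topologies. The LDP for the reference law, with rate $J+J_R$, therefore holds in this topology \cite[Corollary 4.2.6]{DZ}.

Consider now the pair formed by $\rho^N$ and the spectral measure of $Q_R$. By \eqref{cont} and the local boundedness of $\Psi_{R,N}$, the upper and lower exponential rates of small balls around $(\rho,\nu)$ both tend to $J(\rho)+J_R(\nu)-\frac12\Psi_R(\rho,\nu)$. This is read as $\infty$ when $J+J_R=\infty$. By \cite[Theorem 4.1.11 and Lemma 1.2.18]{DZ} the pair satisfies an LDP with this good rate function. By contraction, the spectral measure of $Q_R$ satisfies an LDP with rate $I_R$.

It remains to remove the regularization. The rank inequality and the Hoffman--Wielandt inequality bound the L\'evy distance between the spectral measures of $Q$ and $Q_R$ by
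$$
\sum_i\rho^N_i(|x|>R)+R^{-1/2}(\tr\Gamma^2)^{1/4}.
$$
For each $\delta>0$, the exponential decay rate of the probability that this exceeds $\delta$ tends to infinity with $R$. So the spectral measures of the $Q_R$ are exponentially good approximations. By \cite[Theorem 4.2.16]{DZ}, the spectral measure $\nu_Q$ of $Q$ satisfies the weak LDP with the rate function $I$.

Finally, $\nu_Q(|x|>rt)\le\sum_i\rho^N_i(|x|>t)$ for all $t>0$, so $\nu_Q$ is exponentially tight. Hence the full LDP holds and $I$ is good.
\end{proof}

\end{document}
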